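\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\rea}{\mathbb{R}}
\newcommand{\ste}{\mathbb{V}}
\newcommand{\std}{\mathbb{V}^{\ast}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Ga}{\Gamma}
\newcommand{\hGa}{\hat{\Gamma}}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\pr}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
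\title[Rank rigidity for convex cones]{Rank rigidity for convex projective manifolds of finite volume and for groups cocompact on convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be an irreducible properly convex cone and let $\Gamma$ be a discrete group of unimodular automorphisms of $C$ such that $M=\mathbb{P}^{+}(C)/\Gamma$ has finite volume. Then $\Gamma$ is strongly irreducible and preserves no other properly convex domain. Either $C$ is symmetric, or $\Gamma$ is Zariski dense, contains an element of rank one, and has the whole boundary as its limit set. For closed $M$ these are theorems of Vey, Benoist, Zimmer, and Blayac. A strongly irreducible discrete group that acts cocompactly on a closed convex subset of a properly convex domain either is of rank one or is virtually a uniform lattice in the automorphism group of a symmetric cone of higher rank, and the representations that occur are determined. Both results follow from a rigidity theorem that assumes only the recurrence of a dense set of rays ending in the limit set.
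\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
By theorems of Vey, Benoist, and Zimmer, a closed properly convex projective manifold whose cone does not split either is locally symmetric or has Zariski dense holonomy containing an element that behaves like an axial isometry of a negatively curved space. This is the projective counterpart of the rank rigidity theorem of Ballmann \cite{Ballmann} and of Burns and Spatzier \cite{Burns-Spatzier}. The Riemannian theorem requires only finite volume, whereas the projective one has been available only for closed manifolds. This article proves it for all quotients of finite volume, and proves a corresponding theorem for groups acting cocompactly on a convex subset of the domain.

In all that follows $\ste$ is a real vector space of dimension $N=n+1\geq 2$, $C\subset\ste$ is an open properly convex cone with open dual cone $C^{\ast}$, $\Om=\proj^{+}(C)$ is its set of rays, and $\Ga\subset SL^{\pm}(\ste)$ is a group preserving $C$. The cone is \emph{irreducible} if it is not a product of two cones. The group is \emph{strongly irreducible} if its subgroups of finite index act irreducibly. When $\Ga$ is discrete, $M=\Om/\Ga$ has \emph{finite volume} if
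\begin{align}\label{finitevolume}
\int_{M}\phi_{C}<\infty,\qquad \phi_{C}(x)=\int_{C^{\ast}}e^{-\zeta(x)}\,d\zeta,
\end{align}
where a function homogeneous of degree $-N$ is regarded as a density on $\Om$. By the compactness theorem of Benz\'ecri \cite{Benzecri} and by \cite{Benoist-Hulin}, condition \eqref{finitevolume} is equivalent to the finiteness of the Hilbert volume of $M$. It is also equivalent to the finiteness of the equiaffine volume, the invariant that Fox \cite{Fox} characterizes variationally for closed $M$.

An element of $\Ga$ is \emph{proximal} if it has a single eigenvalue of greatest modulus, counted with multiplicity. The \emph{limit set} $\La\subset\pr\Om$ is the closure of the set of attracting points of proximal elements, and $\La^{\ast}$ is the limit set of the dual group $\Ga^{\ast}$. Suppose that $\gamma$ and $\gamma^{-1}$ are proximal, and let $a^{\pm}\in\bar{C}$ and $\zeta^{\pm}\in\bar{C}^{\ast}$ be the attracting eigenvectors of $\gamma^{\pm1}$ in $\ste$ and in $\std$. Then $\gamma$ has \emph{rank one} if
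\begin{align}\label{rankone}
a^{+}+a^{-}\in C,\qquad \zeta^{+}+\zeta^{-}\in C^{\ast}.
\end{align}
This says that the axis of $\gamma$ lies in $\Om$ and that no point of $\pr\Om$ is joined to both of its ends by segments in $\pr\Om$. The notion is due to Islam \cite{Islam}, who showed that a discrete group containing such an element is virtually cyclic or acylindrically hyperbolic.

The irreducible \emph{symmetric} cones of dimension at least two are the Lorentz cones, which have rank $2$, and the cones of positive definite Hermitian $k\times k$ matrices over $\rea$, $\mathbb{C}$, $\mathbb{H}$, or, for $k=3$, $\mathbb{O}$, which have rank $k\geq3$ \cite{Faraut-Koranyi}.

\begin{theoremA}
Let $C$ be irreducible, let $\Ga$ be discrete, and suppose that $M=\Om/\Ga$ has finite volume.
\begin{enumerate}
\item The group $\Ga$ is strongly irreducible, and $C$ and $-C$ are the only open properly convex cones that it preserves.
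\item Either $C$ is symmetric of rank at least $3$, or $\Ga$ contains an element of rank one and $\La=\pr\Om$.
\item Either $C$ is symmetric, or $\Ga\cap SL(\ste)$ is Zariski dense in $SL(\ste)$.
\end{enumerate}
\end{theoremA}

Nothing is assumed about the ends of $M$, the regularity of $\pr\Om$, or the finite generation of $\Ga$. With the theorem of Islam and the arithmeticity theorem of Margulis, Theorem A shows that $\Ga$ is acylindrically hyperbolic or is an arithmetic lattice of higher rank. Reducible cones are treated in Corollary \ref{reduciblecorollary}.

For closed $M$, (1) is due to Vey \cite{Vey}, (3) is due to Benoist \cite{Benoist-divisibles2}, the dichotomy in (2) is due to Zimmer \cite{Zimmer}, and the equality $\La=\pr\Om$ is due to Blayac \cite{Blayac}. Zimmer's proof rests on Benoist's theorem, which in turn uses the classification of prehomogeneous vector spaces. Here the order is reversed, and (3) is deduced from (2). For noncompact $M$ such statements appear to have been known only for special classes, notably strictly convex domains \cite{Crampon-Marquis} and reflection groups \cite{Flechelles-Hwang, Marquis}. The uniqueness in (1) is recorded as an open question by Fl\'echelles and Hwang \cite{Flechelles-Hwang}.

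The second theorem concerns quotients that may have infinite volume. Let $C_{J}\subset J$ be an irreducible symmetric cone of rank $k\geq3$, and let $G_{J}$ be the identity component of its group of unimodular automorphisms. Below, $c$ and $\lambda$ denote extreme vectors of $\bar{C}_{J}$ and of its dual cone. Their rays are the points and the hyperplanes of a projective space of dimension $k-1$, and incidence means $\lambda(c)=0$. For $p\geq1$ let $J^{(p)}\subset J^{\otimes p}$ be the span of the vectors $c^{\otimes p}$, an irreducible representation of $G_{J}$. The group $\Ga$ is of \emph{Jordan type of degree $p$} if $\ste$ can be identified with $J^{(p)}$ so that the identity component of the Zariski closure of $\Ga$ is the image of $G_{J}$, and $\La$ and $\La^{\ast}$ consist of all the rays of the form $c^{\otimes p}$ and $\lambda^{\otimes p}$. When $p=1$ this forces $C=C_{J}$.

\begin{theoremB}
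Let $\Ga$ be discrete and strongly irreducible, and suppose that it acts cocompactly on a nonempty closed convex subset $\cC$ of $\Om$. Exactly one of the following holds.
\begin{enumerate}
\item The group $\Ga$ contains an element that has rank one for the convex domain formed by the points at Hilbert distance less than $1$ from $\cC$.
\item The group $\Ga$ is of Jordan type, and a subgroup of finite index is a uniform lattice in the image of $G_{J}$.
\end{enumerate}
If the action on $\Om$ is convex cocompact in the sense of Danciger, Gu\'eritaud, and Kassel \cite{DGK}, then in case {\rm(2)} the degree is $1$, so that $\Om$ is symmetric and $\Om/\Ga$ is compact.
\end{theoremB}

Every uniform lattice and every degree occur in (2) (Example \ref{degreeexample}). Theorem B is the projective counterpart of the theorem of Kleiner and Leeb \cite{Kleiner-Leeb} and Quint \cite{Quint} on groups acting cocompactly on convex subsets of symmetric spaces of higher rank. Groups that are not strongly irreducible are not treated in it.

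Theorems A and B are consequences of the next theorem, in which $\Ga$ need not be discrete. Write $\hGa=\rea_{>0}\Ga$.

\begin{theoremC}
Let $\Ga$ be strongly irreducible. Suppose that there are $x\in C$ and a compact set $Q\subset C$ such that, for a dense set of $a\in\La$, the point $x+ta$ lies in $\hGa Q$ for arbitrarily large $t$. Then either $a+b\in C$ for some $a,b\in\La$, or $\Ga$ is of Jordan type. In the second case, if $\bar{C}$ is generated by $\La$, then the degree is $1$.
\end{theoremC}

Some hypothesis of this kind is necessary, because a Zariski dense Schottky subgroup of $SL(3,\rea)$ acting on positive definite matrices satisfies neither alternative.

The proof of Theorem C, in Section \ref{perspectivitysection}, has three steps. Following a recurrent ray to a Baire generic limit point produces a subspace $Y$ such that projection from each limit point in an open set is faithful on the part of the cone in $Y$ (Lemma \ref{tightlemma}). These projections generate a group of automorphisms of a cone in $Y$, which turns out to contain a Levi factor of the Zariski closure (Lemma \ref{levilemma}). If $\dim Y\geq2$, the limit set then contains whole Schubert varieties, and this forces the root system to be of type $A$. The group in the second step is in the spirit of the transitivity group of Brin \cite{Brin} and of the groups of projectivities of buildings used in \cite{Kleiner-Leeb}. The use of limits of automorphisms in $\operatorname{End}(\ste)$ follows \cite{Islam-Zimmer, Zimmer}.

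Section \ref{recurrencesection} derives the hypothesis of Theorem C, and claim (1) of Theorem A, from finiteness of the volume. Section \ref{rankonesection} completes the proofs of Theorems A and B.

\section{Preliminaries}\label{preliminarysection}
This section describes the limits of automorphisms taken along a ray and collects the facts about limit sets and weights that are used later. A nonzero vector and the ray it spans are denoted by the same letter.

Write $v\leq w$ if $w-v\in\bar{C}$. For $x\in C$, the norm
\begin{align*}
|v|_{x}=\max\{|\zeta(v)|:\zeta\in\bar{C}^{\ast},\ \zeta(x)=1\}
\end{align*}
has unit ball $\{-x\leq v\leq x\}$. It depends continuously on $x$, decreases as $x$ increases, and satisfies $|gv|_{gx}=|v|_{x}$ for $g\in\hGa$. The associated distance is written $\dist_{x}$.

For nonzero $a\in\pr C$, let $a^{\perp}=\{\zeta\in\bar{C}^{\ast}:\zeta(a)=0\}$, let $Z_{a}$ be its span, and let $V_{a}\subset\ste$ be the annihilator of $Z_{a}$. As $t\to\infty$, the norm $|v|_{x+ta}$ decreases to the seminorm
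\begin{align*}
|v|_{x,a}=\max\{|\zeta(v)|:\zeta\in a^{\perp},\ \zeta(x)=1\},
\end{align*}
whose kernel is $V_{a}$. For a closed convex cone $S$, possibly $\{0\}$, let
\begin{align}\label{deltadefined}
\delta_{S}(w,a)=\inf_{v\in S}|w-v|_{x,a}=\inf_{t>0}\dist_{x+ta}(w,S).
\end{align}
It vanishes exactly when $w\in\overline{S+V_{a}}$.

Let $\cS$ be the closure of $\hGa$ in $\operatorname{End}(\ste)$. It is a semigroup, and it maps every closed $\Ga$-invariant cone, convex or not, into itself. A \emph{return sequence} for $(x,a)$ consists of $g_{i}\in\hGa$ and $t_{i}\to\infty$ such that $g_{i}(x+t_{i}a)$ converges to a point $o\in C$.

\begin{lemma}\label{returnlemma}
After passing to a subsequence of a return sequence, $g_{i}\to\pi$ and $t_{i}^{-1}g_{i}^{-1}\to\sigma$, where $\pi,\sigma\in\cS$, $\sigma o=a$, and $\sigma\pi=0$. Let $Y=\pi(\ste)$, $z=\pi x$, and $a_{\infty}=\lim t_{i}g_{i}a=o-z$.
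\begin{enumerate}
\item For every closed convex $\Ga$-invariant cone $S$, $\pi^{-1}(S)=\overline{S+V_{a}}$ and $S\cap Y=\overline{\pi(S)}$. In particular $\ker\pi=V_{a}$.
\item If $a$ is extreme in $\bar{C}$, then $\sigma=a\otimes\ell$ for some $\ell\in\bar{C}^{\ast}$ that vanishes on $Y$ and satisfies $\ell(a_{\infty})=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $t_{i}\geq1$ there holds $x\leq x+t_{i}a\leq t_{i}(x+a)$. Hence the sequences $g_{i}$ and $t_{i}^{-1}g_{i}^{-1}$ are bounded, and the identities for their limits are immediate. Since $\dist_{o}(\pi w,S)=\lim\dist_{x+t_{i}a}(w,S)=\delta_{S}(w,a)$, the first identity of (1) holds. The second follows from it and from $\pi(S)\subset S$. Every $v\in\bar{C}$ is bounded above by a multiple of $o$, so $\sigma v$ lies between $0$ and a multiple of $a$. This gives (2).
\end{proof}

For the rest of this section $\Ga$ is strongly irreducible. By \cite{Benoist-cones}, $\Ga$ then contains a proximal element. Consequently the identity component $G$ of its Zariski closure is semisimple and absolutely irreducible, and its highest restricted weight $\chi$ has multiplicity one. Replacing $\Ga$ by $\Ga\cap G$ changes neither the limit sets nor the validity of the hypothesis of Theorem C, and this replacement is made whenever $G$ is used.

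Let $\Pi$ be the set of simple restricted roots, $W$ the Weyl group, $w_{0}$ its longest element, $\iota=-w_{0}$, $P$ a minimal parabolic subgroup, and $\cF=G/P$. Let $X\subset\proj(\ste)$ and $X^{\ast}\subset\proj(\std)$ be the orbits of the highest weight lines. They are equivariant quotients of $\cF$, and the images of $\xi\in\cF$ are written $a(\xi)$ and $\zeta(\xi)$.

The following facts are from \cite{Benoist-asymptotic}. There is a nonempty closed invariant set $\La_{\cF}\subset\cF$ that is contained in every other one. It is Zariski dense, and its images in $X$ and $X^{\ast}$ are $\La$ and $\La^{\ast}$. The set $\La$ lies in every nonempty closed invariant subset of $\proj(\ste)$. The pairs $(\gamma^{+},\gamma^{-})$ of attracting and repelling flags of loxodromic elements of $\Ga$ are dense in $\La_{\cF}\times\La_{\cF}$.

By minimality, finitely many translates of a nonempty open subset of $\La_{\cF}$ cover $\La_{\cF}$, so such a subset is Zariski dense. For the same reason, if $a\in\La$ and $O\subset\La$ is open and nonempty, then the set
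\begin{align}\label{gammao}
\Ga_{O}=\{\gamma\in\Ga:\gamma^{-1}a\in O\}
\end{align}
is Zariski dense in $G$, because finitely many of its translates cover $\Ga$.

For $\Theta\subset\Pi$ let $V_{\Theta}$ be the sum of the weight spaces with weights in $\chi-\mathbb{N}\Theta$, and let $p_{\Theta}$ be the projection onto it along the other weight spaces. Identify $V_{\Theta}^{\ast}$ with the image of $p_{\Theta}^{\ast}$. Let $L_{\Theta}N_{\Theta}$ and $L_{\Theta}N_{\Theta}^{-}$ be the standard and opposite parabolic subgroups whose Levi factor has simple roots $\Theta$. The following facts are standard.
\begin{enumerate}
\item[(a)] The group $N_{\Theta}$ fixes $V_{\Theta}$ pointwise, and $p_{\Theta}u=p_{\Theta}$ for $u\in N_{\Theta}^{-}$. The group $L_{\Theta}$ is absolutely irreducible on $V_{\Theta}$, and $\dim V_{\Theta}=1$ exactly when $\chi$ is orthogonal to $\Theta$. By the Bruhat decomposition, the identity component $L_{\Theta}^{0}$ is transitive on $X\cap\proj(V_{\Theta})$ and on $X^{\ast}\cap\proj(V_{\Theta}^{\ast})$.
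\item[(b)] A simple factor of $G$ that fixed the highest weight line would act trivially. Hence $G$ has no compact factor and $\chi$ is not orthogonal to any connected component of $\Pi$. It follows that every simple root has positive coefficient in $\chi-w_{0}\chi$.
\item[(c)] Let $g_{i}\in G$. Pass to a subsequence along which each simple root converges or tends to infinity on the Cartan projections of the $g_{i}$, and let $\Theta$ be the set of those that converge. By the Cartan decomposition, every nonzero limit of positive multiples of the $g_{i}$ is a positive multiple of $gp_{\Theta}g'$ for some $g,g'\in G$. The same holds for the $g_{i}^{-1}$ with $\iota\Theta$ in place of $\Theta$.
\end{enumerate}

\section{Recurrence and irreducibility for quotients of finite volume}\label{recurrencesection}
This section shows that finite volume implies a recurrence property analogous to the duality condition of Riemannian geometry. Only that property is used afterwards.

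\begin{definition}
Let $x\in C$ and let $a$ be an extreme ray of $\bar{C}$. The pair $(x,a)$ is \emph{recurrent} if it has a return sequence such that $o=x$ and the rays $g_{i}a$ converge to $a$. The group $\Ga$ is \emph{recurrent on $C$} if the recurrent pairs are dense among all the pairs $(x,a)$ with $a$ extreme.
\end{definition}

The line $x+\rea a$ meets $\pr C$ in exactly one point $b$, which depends continuously on $(x,a)$. The vector $a$ can be scaled so that $x=a+b$. For a recurrent pair, in the notation of Lemma \ref{returnlemma}, $a_{\infty}$ is a multiple of $a$, and $z=x-a_{\infty}$ lies in $\pr C$ because $\ell(z)=0$. Hence
\begin{align}\label{recurrentpair}
z=b,\qquad a_{\infty}=a,\qquad \ell\in b^{\perp},\qquad \ell(a)=1.
\end{align}

The invariant measure in the next proof is a time change of the Holmes--Thompson measure of the Funk metric, for which see \cite{Faifman}.

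\begin{lemma}\label{recurrencelemma}
If $\Ga$ is discrete and $M$ has finite volume, then every subgroup of finite index of $\Ga$ is recurrent on $C$, and its dual is recurrent on $C^{\ast}$.
\end{lemma}
\begin{proof}
The integrals $\int_{M}\phi_{C}$ and $\int_{M^{\ast}}\phi_{C^{\ast}}$, where $M^{\ast}=\proj^{+}(C^{\ast})/\Ga^{\ast}$, both equal the integral of $e^{-\zeta(x)}$ over $(C\times C^{\ast})/\hGa$. So it suffices to treat $\Ga$ itself.

Fix a Euclidean structure, and let $d\mathcal{H}$ be the hypersurface measure on $\pr C^{\ast}$. At almost every $\zeta\in\pr C^{\ast}$ there is an inner unit normal $a_{\zeta}\in\bar{C}$. It spans $\bar{C}\cap\ker\zeta$, so it is extreme. The $\ste$-valued measure $a_{\zeta}\,d\mathcal{H}$ is the derivative of the indicator function of $C^{\ast}$. Consequently the measure
\begin{align*}
d\nu=|a_{\zeta}|_{x}\,dx\,d\mathcal{H}(\zeta)\quad\text{on}\quad\mathcal{P}=\{(x,\zeta)\in C\times\pr C^{\ast}:\zeta(x)\leq1\}
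\end{align*}
does not depend on the Euclidean structure and is invariant under $\hGa$.

Write $x=b+ra_{\zeta}$ with $b\in\pr C$ and $r>0$. Then $|a_{\zeta}|_{x}=1/r$. The flow that fixes $\zeta$ and $b$ and multiplies $r$ by $e^{s}$ is complete, preserves $\zeta(x)$, and commutes with $\hGa$. It preserves $\nu$ because it preserves $dr/r$.

The measure induced on $\mathcal{P}/\hGa$ has mass $\int_{M}f$, where $f(x)=\int_{\zeta(x)\leq1}|a_{\zeta}|_{x}\,d\mathcal{H}$. The ratio $f(x)/\phi_{C}(x)$ is a linear invariant of $(C,x)$. To bound it, it can therefore be supposed, by John's theorem, that $|\cdot|_{x}$ is within a factor $\sqrt{N}$ of the Euclidean norm. The convex body $B=\{\zeta\in\bar{C}^{\ast}:\zeta(x)\leq1\}$ lies in the unit ball of the dual norm, and $B-B$ contains that ball. So the surface area of $B$ is bounded above, and its volume $\phi_{C}(x)/N!$ is bounded below, in terms of $N$. Hence $f/\phi_{C}$ is bounded and the mass is finite.

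Push the measure forward to the quotient by $\hGa$ of the space of pairs formed by a point of $C$ and a ray of $\pr C$. By the Poincar\'e recurrence theorem, $(x,a_{\zeta})$ is recurrent for almost every $(x,\zeta)$. If a ray $a_{0}$ is exposed by $\zeta_{0}$, then $a_{\zeta}\to a_{0}$ as $\zeta\to\zeta_{0}$. By the theorem of Straszewicz the exposed rays are dense among the extreme rays. Hence the recurrent pairs are dense.
\end{proof}

\begin{lemma}\label{irreduciblelemma}
Let $C$ be irreducible, and suppose that every subgroup of finite index of $\Ga$ is recurrent on $C$. Then $\Ga$ is strongly irreducible, $\La$ is the closure of the set of extreme rays of $\bar{C}$, and $\pm C$ are the only invariant open properly convex cones. Moreover, the hypothesis of Theorem C holds.
\end{lemma}
\begin{proof}
Let $E$ and $E^{\ast}$ be the closures of the sets of extreme rays of $\bar{C}$ and $\bar{C}^{\ast}$. Let $a_{0}$ be extreme, and let $\ell_{0}$ be an exposed ray of $\bar{C}^{\ast}$ with $\ell_{0}(a_{0})=1$. There is $b_{0}\in\pr C$ such that $\ell_{0}$ spans $b_{0}^{\perp}$. No nonzero element of $\bar{C}^{\ast}$ vanishes at both $a_{0}$ and $b_{0}$, so $a_{0}+b_{0}\in C$. Choose recurrent pairs $(a+b,a)$ converging to $(a_{0}+b_{0},a_{0})$. By \eqref{recurrentpair}, the corresponding operators $a\otimes\ell\in\cS$ converge to $a_{0}\otimes\ell_{0}$. By density, $a\otimes\ell\in\cS$ whenever $a\in E$, $\ell\in E^{\ast}$, and $\ell(a)>0$.

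Join $a\in E$ to $\ell\in E^{\ast}$ when $\ell(a)>0$. Since $E^{\ast}$ spans $\std$, the subspaces of $\ste$ spanned by the connected components of this graph are independent, and $\bar{C}$ is the product of its intersections with them. So the graph is connected. Since $(a\otimes\ell)(a'\otimes\ell')=\ell(a')\,a\otimes\ell'$, it follows that
\begin{align}\label{allrankone}
a\otimes\ell\in\cS\qquad\text{for all } a\in E \text{ and }\ell\in E^{\ast}.
\end{align}
Hence $\Ga$ spans $\operatorname{End}(\ste)$. The same holds for its subgroups of finite index, so $\Ga$ is strongly irreducible. The closed invariant set $E$ contains $\La$, and applying \eqref{allrankone} to a point of $\La$ shows that $E\subset\La$.

Let $C'$ be an invariant open properly convex cone. After a change of sign, some $\ell\in E^{\ast}$ is positive at some point of $C'$. Then $E\subset\bar{C}'$ by \eqref{allrankone}, so $C\subset C'$. Since $\bar{C}'$ contains no line, \eqref{allrankone} also shows that no $\ell\in E^{\ast}$ is negative at a point of $C'$. So $C'=C$.

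Finally fix $x\in C$. For a dense set of $a\in\La$ there is a recurrent pair $(x',a)$ with $x/2\leq x'\leq2x$. Its return sequence carries $x+t_{i}a$ into the compact set $Q=\{x/5\leq v\leq5x\}$ for large $i$.
\end{proof}

\section{Projections from a generic limit point and the proof of Theorem C}\label{perspectivitysection}
In this section $\Ga\subset G$ and $x$ are as in Theorem C. Let $D$ and $D'$ be the convex cones generated by $\La$ and $\La^{\ast}$, and let $\hat{D}$ be the dual cone of $D'$. They are closed and contain no line, and $D\subset\bar{C}\subset\hat{D}$. The letter $S$ denotes any of the cones $\{0\}$, $D$, and $\hat{D}$. Points of $\La$ are normalized by $|a|_{x}=1$ where convergence is concerned.

\begin{lemma}\label{genericlemma}
There is $a\in\La$, extreme in $\bar{C}$, such that $(x,a)$ has a return sequence and, for all $S$ and all $w\in\ste$,
\begin{align}\label{jointlimit}
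\delta_{S}(w,b)\to\delta_{S}(w,a),\qquad \dist_{x+tb}(w,S)\to\delta_{S}(w,a)
\end{align}
as $b\to a$ in $\La$ and $t\to\infty$.
\end{lemma}
\begin{proof}
Each of the three conditions holds on a residual subset of $\La$. For the existence of a return sequence this follows from the hypothesis, after replacing $Q$ by a relatively compact open neighborhood in $C$.

The extreme rays of $\bar{C}$ form a $G_{\delta}$ set. If $\gamma$ is proximal with attracting vector $a^{+}$, then a multiple of $\gamma$ preserves the face of $\bar{C}$ generated by $a^{+}$ and fixes the point $a^{+}$ of its relative interior. All its eigenvalues on the span of this face therefore have modulus one, so the face is a ray. Hence the extreme rays are dense in $\La$.

By \eqref{deltadefined}, $\delta_{S}(w,b)$ is upper semicontinuous in $b$, and it is Lipschitz in $w$, uniformly in $b$. By the Baire theorem there is a residual set of points $a$ at which it is continuous in $b$ for every $w$. For $t\geq t_{0}$,
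\begin{align*}
\delta_{S}(w,b)\leq\dist_{x+tb}(w,S)\leq\dist_{x+t_{0}b}(w,S).
\end{align*}
Letting $b\to a$ and then $t_{0}\to\infty$ gives the second limit in \eqref{jointlimit}.
\end{proof}

Fix such an $a$ and a return sequence, and use the notation of Lemma \ref{returnlemma}. Let $m=\dim Y=\dim Z_{a}$. The set
\begin{align*}
U=\{b\in\La:z+b\in C\}
\end{align*}
is open in $\La$ and contains $a_{\infty}$. For $\gamma\in\Ga$ let $\tau(\gamma)=\pi\gamma|_{Y}\in\operatorname{End}(Y)$. Recall the notation \eqref{gammao}.

\begin{lemma}\label{tightlemma}
For $\gamma\in\Ga_{U}$, the map $\tau(\gamma)$ is invertible and maps each of $D\cap Y$ and $\hat{D}\cap Y$ onto itself.
\end{lemma}
\begin{proof}
Let $b\in U$. Then $\ell(b)=\ell(z+b)>0$, and the vectors $b_{i}=t_{i}^{-1}g_{i}^{-1}b$, whose rays lie in $\La$, converge to $\ell(b)a$. For $s>0$ and $w\in\ste$, the invariance of $S$ and \eqref{jointlimit} give
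\begin{align*}
\dist_{z+sb}(\pi w,S)=\lim_{i}\dist_{g_{i}x+sb}(g_{i}w,S)=\lim_{i}\dist_{x+st_{i}b_{i}}(w,S)=\delta_{S}(w,a).
\end{align*}
So, for $y\in Y$, the distance $\dist_{z+sb}(y,S)$ does not depend on $s$. If $y\in\overline{S+V_{b}}$, this distance tends to $0$ as $s\to\infty$, so it vanishes. This shows that
\begin{align}\label{tight}
Y\cap\overline{S+V_{b}}=Y\cap S.
\end{align}
Now take $b=\gamma^{-1}a$. By Lemma \ref{returnlemma}(1), $(\pi\gamma)^{-1}(S)=\overline{S+V_{b}}$. By \eqref{tight}, the preimage of $S\cap Y$ under $\tau(\gamma)$ is $S\cap Y$. The case $S=\{0\}$ gives the invertibility, and the other two cases give the rest.
\end{proof}

By (c), after conjugating the Cartan data, $Y=V_{\Theta}$ and $\pi$ is a positive multiple of $p_{\Theta}g_{0}$, for some $\Theta\subset\Pi$ and $g_{0}\in G$. Since $\sigma$ has rank one, (a) and (c) show that
\begin{align}\label{orthogonal}
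\chi\text{ is orthogonal to }\iota\Theta.
\end{align}
Because $\iota$ preserves each connected component of $\Pi$, it follows from (b) that $\Theta$ contains no component.

\begin{lemma}\label{levilemma}
The group $L_{\Theta}^{0}$ preserves $D\cap Y$ and $\hat{D}\cap Y$.
\end{lemma}
\begin{proof}
It can be supposed that $m\geq2$. Let $\mathbf{L}\subset PGL(Y)$ be the Zariski closure of the image of $L_{\Theta}$. It is Zariski connected and, by (a), semisimple. For those $g\in G$ for which $p_{\Theta}g|_{Y}$ is invertible, let $\Phi(g)$ be its class in $PGL(Y)$. On the dense set $N_{\Theta}^{-}L_{\Theta}N_{\Theta}$, the element $\Phi(g)$ is the class of the Levi component of $g$. So $\Phi$ is a dominant rational map to $\mathbf{L}$. It is defined near the identity and trivial on $N_{\Theta}$, and the class of $\tau(\gamma)$ is $\Phi(g_{0}\gamma)$.

Let $H\subset\mathbf{L}$ be the closed subgroup preserving the images of the two cones in $\proj(Y)$. By Lemma \ref{tightlemma} it contains $\Phi(g_{0}\Ga_{U})$, so it is Zariski dense. Its Lie algebra is therefore an ideal. Suppose that this ideal is proper, and let $q$ be the adjoint representation of $\mathbf{L}$ on a simple ideal not contained in it. Then $q$ is trivial on the identity component $H^{0}$ and has nonzero differential. Let $F=q\circ\Phi$.

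Fix $\gamma_{1}\in\Ga_{U}$ and $\rho\in\gamma_{1}^{-1}\Ga_{U}$. Let $\gamma\in\Ga$ be such that $b=\gamma^{-1}a$ is close to $b_{1}=\gamma_{1}^{-1}a$. Then $\gamma$ and $\gamma\rho$ lie in $\Ga_{U}$. If $p_{b}$ denotes the projection onto $Y$ along $V_{b}=\ker\pi\gamma$, then $\pi\gamma=\tau(\gamma)p_{b}$, so
\begin{align}\label{perspectivity}
\tau(\gamma)^{-1}\tau(\gamma\rho)=p_{b}\,\rho|_{Y}.
\end{align}
As $b\to b_{1}$ in the orbit $\Ga a$, the rays $\gamma_{1}b$ converge to $a$. By \eqref{jointlimit} for $S=\{0\}$, every limit of the subspaces $V_{\gamma_{1}b}$ is contained in $V_{a}$. These subspaces all have codimension $m$, so $V_{b}\to V_{b_{1}}$.

Hence there is a neighborhood $O$ of $b_{1}$ such that, for $\gamma\in\Ga_{O}$, the classes of the maps \eqref{perspectivity} lie in a single connected component of $H$. Applying $q$ gives
\begin{align*}
F(g_{0}\gamma)^{-1}F(g_{0}\gamma\rho)=F(g_{0}\gamma_{1})^{-1}F(g_{0}\gamma_{1}\rho).
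\end{align*}
By Zariski density, first in $\gamma$ and then in $\rho$, this is an identity of rational functions on $G\times G$. Thus $F(g)^{-1}F(g\rho)$ does not depend on $g$. Taking $g=1$ shows that $F(g\rho)=F(g)F(\rho)$ near the identity.

So $dF$ is a nonzero homomorphism of Lie algebras whose kernel contains the Lie algebra of $N_{\Theta}$. The latter meets every simple ideal of the Lie algebra of $G$, because $G$ has no compact factor and $\Theta$ contains no component of $\Pi$. Hence $dF=0$, a contradiction. Therefore $H$ contains the identity component of $\mathbf{L}$.
\end{proof}

For $\xi=gP\in\cF$ let $Y(\xi)=gV_{\Theta}$ and $Z(\xi)=gw_{0}V_{\Theta}^{\ast}$. Both are well defined and have dimension $m$.

\begin{lemma}\label{schubertlemma}
For every $\xi\in\La_{\cF}$,
\begin{align}\label{schubert}
X\cap\proj(Y(\xi))\subset\La,\qquad X^{\ast}\cap\proj(Z(\xi))\subset\La^{\ast}.
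\end{align}
\end{lemma}
\begin{proof}
The flags satisfying either inclusion form a closed invariant set. So it suffices to find, for each inclusion, one flag that satisfies it.

The map $\pi$ carries each ray of $\La$ not in its kernel to a ray of $\La$. Hence the nonzero cone $D\cap Y=\overline{\pi(D)}$ is generated by the compact set $\La\cap\proj(Y)$, and its extreme rays lie in that set. They form a nonempty subset of $X\cap\proj(Y)$ which, by Lemma \ref{levilemma}, is invariant under $L_{\Theta}^{0}$. By (a) this subset is all of $X\cap\proj(Y)$. This is the first inclusion for $\xi=P$.

The transpose of $\pi$ identifies $Y^{\ast}$ with $Z_{a}=g_{0}^{-1}V_{\Theta}^{\ast}$. It carries the dual cone of $\hat{D}\cap Y=\overline{\pi(\hat{D})}$ onto $D'\cap Z_{a}=D'\cap a^{\perp}$. The latter is thus a nonzero face of $D'$, so its extreme rays lie in $\La^{\ast}$. By Lemma \ref{levilemma} they are permuted by $g_{0}^{-1}L_{\Theta}^{0}g_{0}$. By (a) they exhaust $X^{\ast}\cap\proj(Z_{a})$. This is the second inclusion for $\xi=g_{0}^{-1}w_{0}P$.
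\end{proof}

\begin{proof}[Proof of Theorem C]
If $m=1$, then $z$ spans $D\cap Y$, so $z\in\La$. Since $a_{\infty}\in\La$ and $z+a_{\infty}=o\in C$, the first alternative holds. Suppose henceforth that $m\geq2$. By (a), some $\al\in\Theta$ is not orthogonal to $\chi$, and $\al\notin\iota\Theta$ by \eqref{orthogonal}.

Choose $\xi\in\La_{\cF}$ with $a(\xi)=a$, and choose $\eta\in\La_{\cF}$ opposite to $\xi$. Take new Cartan data for which $\xi=P$ and $\eta=w_{0}P$. The space $Z(\xi)$ is dual to the sum of the weight spaces with weights in $w_{0}\chi+\mathbb{N}\iota\Theta$. By (b), $\chi$ is not among these weights, so $Z(\xi)$ annihilates $a$. By \eqref{schubert}, $Z(\xi)$ is spanned by elements of $\bar{C}^{\ast}$. Hence $Z(\xi)\subset Z_{a}$, and equality holds because both have dimension $m$.

The line of weight $-s_{\al}\chi$ in $\std$ lies in $X^{\ast}\cap\proj(Z(\eta))$, so it lies in $\La^{\ast}$. It annihilates $a$ because $s_{\al}\chi\neq\chi$. It is therefore contained in $Z_{a}=Z(\xi)$, which means that
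\begin{align}\label{bottom}
s_{\al}\chi-w_{0}\chi\in\mathbb{N}\iota\Theta.
\end{align}
Write $\chi-s_{\al}\chi=j\al$. By \eqref{bottom} and (b), $\iota\Theta=\Pi\setminus\{\al\}$, and $\al$ has coefficient $j$ in $\chi-w_{0}\chi$. By \eqref{orthogonal}, $\al$ is the only simple root not orthogonal to $\chi$, so $\Pi$ is connected. Since $\al\in\Theta=\Pi\setminus\{\iota\al\}$, the rank is at least two.

Every $w\chi\neq\chi$ lies between $w_{0}\chi$ and $s_{\al}\chi$ in the dominance order, so $\al$ has coefficient $j$ in $\chi-w\chi$. Hence all these weights have the same inner product with $\chi$, and $W\chi$ is the set of vertices of a regular simplex. The reflections of $W$ act on the vertices as transpositions and generate a transitive group, which must be the symmetric group. So the restricted root system is $A_{k-1}$ with $k\geq3$, and $\al$ is an end node.

The simple real Lie algebras with this restricted root system are $\mathfrak{sl}(k,\rea)$, $\mathfrak{sl}(k,\mathbb{C})$, $\mathfrak{sl}(k,\mathbb{H})$, and, for $k=3$, $\mathfrak{e}_{6(-26)}$ \cite[Chapter X]{Helgason-DG}. These are the Lie algebras of the groups $G_{J}$. Thus $X$ and $X^{\ast}$ are the sets of points and hyperplanes of a projective space of dimension $k-1$. In these terms \eqref{schubert} says that every point of a hyperplane in $\La^{\ast}$ belongs to $\La$, and every hyperplane through a point of $\La$ belongs to $\La^{\ast}$. Any two points lie in a common hyperplane, so $\La=X$ and $\La^{\ast}=X^{\ast}$.

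Being connected, $G$ preserves $D$ and $\hat{D}$. A maximal compact subgroup of $G$ therefore fixes a nonzero vector of $\ste$. By the Cartan--Helgason theorem \cite[Chapter V, Theorem 4.1]{Helgason-GGA}, such an irreducible representation is determined by $\chi$, and $\langle\chi,\al\rangle/\langle\al,\al\rangle$ is a positive integer $p$. For the representation $J$ this integer is $1$, so $\ste=J^{(p)}$, and $\Ga$ is of Jordan type of degree $p$.

Suppose finally that $p\geq2$. The space $Y$ is spanned by the points of a hyperplane $\lambda_{1}$. Choose a hyperplane $\lambda_{2}$ through the point $a_{\infty}$. The functional $\lambda_{1}\otimes\lambda_{2}^{\otimes(p-1)}$ is nonzero on $\ste$, is nonnegative on $D$, and vanishes at $o=z+a_{\infty}\in C$. Hence $D\neq\bar{C}$.
\end{proof}

\section{Elements of rank one and the proofs of Theorems A and B}\label{rankonesection}
For strongly irreducible $\Ga$, consider the open invariant subsets
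\begin{align*}
\mathcal{O}=\{(\xi,\eta):a(\xi)+a(\eta)\in C\},\qquad \mathcal{O}^{\ast}=\{(\xi,\eta):\zeta(\xi)+\zeta(\eta)\in C^{\ast}\}
\end{align*}
of $\La_{\cF}\times\La_{\cF}$. A loxodromic $\gamma$ has rank one exactly when $(\gamma^{+},\gamma^{-})\in\mathcal{O}\cap\mathcal{O}^{\ast}$.

\begin{lemma}\label{rankonelemma}
If $\mathcal{O}$ and $\mathcal{O}^{\ast}$ are nonempty, then $\Ga$ contains an element of rank one. If moreover $\Ga$ is recurrent on $C$, then $\La=\pr\Om$.
\end{lemma}
\begin{proof}
Choose a loxodromic $\gamma$ with $(\gamma^{+},\gamma^{-})\in\mathcal{O}$. If $\xi\in\La_{\cF}$ is opposite to $\gamma^{-}$, then $\gamma^{i}\xi\to\gamma^{+}$, so $(\xi,\gamma^{-})\in\mathcal{O}$. The set $\mathcal{O}^{\ast}$ contains a product $O_{1}\times O_{2}$ of nonempty open sets. By minimality, after conjugating $\gamma$, it can be supposed that $\gamma^{-}\in O_{2}$. The Zariski dense set $O_{1}$ contains a flag opposite to $\gamma^{-}$. So $\mathcal{O}\cap\mathcal{O}^{\ast}$ is nonempty, and it contains the pair of fixed flags of a loxodromic element.

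Now let $\gamma$ have rank one. Let $\zeta\in(a^{+})^{\perp}$, and let $\mu$ be the eigenvalue of $\gamma$ on $a^{-}$. The functionals $\mu^{-i}\zeta\circ\gamma^{i}$ lie in $\bar{C}^{\ast}$ and take the same value at $a^{+}+a^{-}\in C$, so they are bounded. Since all other eigenvalues of $\gamma$ have modulus greater than $\mu$, $\zeta$ is a multiple of $\zeta^{+}$. Likewise $\zeta^{-}$ spans $(a^{-})^{\perp}$. By \eqref{rankone}, all pairs $(a,b)$ of boundary points near $(a^{+},a^{-})$ therefore satisfy
\begin{align}\label{transverse}
\zeta+\zeta'\in C^{\ast}\qquad\text{for all nonzero }\zeta\in a^{\perp}\text{ and }\zeta'\in b^{\perp}.
\end{align}

Let $(x,a)$ be a recurrent pair, with $x=a+b$, that satisfies \eqref{transverse}. It is claimed that $\dim Y=1$. Otherwise the cone $\overline{\pi(\bar{C})}\subset\bar{C}$ has a nonzero point $v=\pi w$ in its boundary relative to $Y$. Since $\pi^{-1}(\bar{C})=\overline{\bar{C}+V_{a}}$ is the dual cone of $a^{\perp}$, some nonzero $\zeta\in a^{\perp}$ vanishes at $w$. The functionals $\zeta\circ g_{i}^{-1}\in\bar{C}^{\ast}$ take the value $\zeta(x)$ at $g_{i}(x+t_{i}a)$, and these points converge to $x$. So a subsequence converges to a nonzero functional, which vanishes at $v$ and at $a_{\infty}=a$. But $\ell\in b^{\perp}$ also vanishes at $v$, contrary to \eqref{transverse}.

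Hence $Y$ is spanned by $z=b$. Since $\pi\in\cS$ does not annihilate $\La$, it follows that $b\in\La$. If $b_{0}\in\pr C$ is close to $a^{-}$, then $(a^{+}+b_{0},a^{+})$ is a limit of such recurrent pairs, so $b_{0}\in\La$. Thus $\La$ contains a neighborhood of $a^{-}$ in $\pr\Om$. The closure of every orbit in $\pr\Om$ contains $\La$, so every orbit meets this neighborhood. Hence $\La=\pr\Om$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{recurrencelemma}, Lemma \ref{irreduciblelemma} applies to $(C,\Ga)$ and to $(C^{\ast},\Ga^{\ast})$. This proves (1). It also shows that Theorem C applies to both, and that $\bar{C}$ and $\bar{C}^{\ast}$ are generated by the limit sets. If the second alternative of Theorem C holds for one of them, the degree is $1$ and $C$ is symmetric of rank at least $3$. Otherwise $\mathcal{O}$ and $\mathcal{O}^{\ast}$ are nonempty, and Lemma \ref{rankonelemma} gives (2).

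To prove (3) it can be supposed that $\La=\pr\Om$. Then the orbit $X_{\mathbb{C}}$ of the highest weight line under the complexification of $G$ contains $\pr\Om$, so its complex dimension is $n-1$ or $n$. By a theorem of Kostant, $X_{\mathbb{C}}$ is an intersection of quadrics \cite{Lichtenstein}. If its dimension is $n-1$, it is therefore a smooth quadric, $\pr\Om$ is a component of its real locus, and $C$ is a Lorentz cone.

If its dimension is $n$, the complexification of $G$ is transitive on complex projective space, so it is the special linear group or the symplectic group \cite{Onishchik}. In the second case $G$ preserves a symplectic form $\omega$. By (1), applied to the dual of $\Ga\cap G$, the map $x\mapsto\omega(x,\cdot)$ carries $C$ onto $\pm C^{\ast}$. This is impossible because $\omega(x,x)=0$. Hence $G=SL(\ste)$.
\end{proof}

\begin{corollary}\label{reduciblecorollary}
Let $C$ be any open properly convex cone having a quotient of finite volume. Each irreducible factor of $C$ either is symmetric, or has a discrete and Zariski dense group of automorphisms of determinant one that contains an element of rank one.
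\end{corollary}
\begin{proof}
A subgroup of finite index preserves each irreducible factor $C_{i}$. Let $\Ga_{i}$ be the group formed by the unimodular positive multiples of the restrictions of its elements. Every extreme ray of $\bar{C}$ lies in one factor, so recurrence passes from $C$ to $C_{i}$, and likewise for duals and for subgroups of finite index. Apart from Lemma \ref{recurrencelemma}, the proof of Theorem A does not use discreteness, so it applies to $\Ga_{i}$. If $C_{i}$ is not symmetric, its group of automorphisms of determinant one is therefore Zariski dense. The Lie algebra of this group is then a proper ideal of a simple Lie algebra, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $K\subset\bar{C}$ be the closed cone over $\cC$. It contains $\La$. For $x\in K\cap C$ and $v\in K$, the ray $x+tv$ lies over $\cC$, so Theorem C applies.

Suppose that the first alternative of Theorem C holds. Then there is a loxodromic $\gamma$ with $x=a^{+}+a^{-}\in C$. It is shown, by an argument from \cite{Islam}, that $\zeta^{+}+\zeta^{-}$ is positive on $K\setminus\{0\}$. Otherwise the nonzero $\gamma$-invariant cone $K\cap\ker\zeta^{+}\cap\ker\zeta^{-}$ contains an eigenvector $v$ of $\gamma$. Take a return sequence for $(x,v)$. The point $\gamma(x+tv)$ lies between two fixed positive multiples of $x+tv$, so the elements $g_{i}\gamma g_{i}^{-1}\in\Ga$ are bounded. By discreteness they are constant along a subsequence. After multiplying the $g_{i}$ on the left by a fixed element, it can be supposed that they commute with $\gamma$.

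Then $\pi$ commutes with $\gamma$, so $\pi a^{\pm}$ is a multiple of $a^{\pm}$. It is a positive multiple, because $\zeta^{\mp}\in v^{\perp}$ does not vanish at $a^{\pm}$. Hence $\pi x\in C$. This contradicts $\sigma\pi=0$, since $\sigma$ is nonzero and preserves $\bar{C}$.

Let $\Om'$ be the domain described in (1). Every vector over the closure of $\Om'$ is bounded below by a nonzero vector of $K$, so $\zeta^{+}+\zeta^{-}$ is positive on it. The axis of $\gamma$ lies in $\cC\subset\Om'$. Hence $\gamma$ has rank one for $\Om'$.

Suppose now that $\Ga$ is of Jordan type of degree $p$. Any two points of $\La$ are annihilated by a point of $\La^{\ast}$, so (1) fails. The group $G$ preserves the interior of $D$, which lies over $\cC$, and it acts properly on the interior of $\hat{D}$, which contains $C$. Since $\Ga$ is cocompact on $\cC$, it follows that $\Ga\cap G$ is cocompact in $G$. This is (2).

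Suppose finally that the action is convex cocompact and that $p\geq2$. The convex core, which is the convex hull in $\Om$ of the accumulation points of all orbits, has no smaller nonempty closed convex invariant subset \cite{DGK}. So it is the part of $\Om$ over which $D$ lies, and all those accumulation points lie in $D$.

Let $u=\sum_{r=1}^{k}c_{r}^{\otimes p}$, where $\sum c_{r}\in C_{J}$. This vector is interior to $\hat{D}$ and is the limit of vectors $u_{i}$ interior to $D$. Choose $h_{i}\in\hGa$ such that a subsequence of $h_{i}u_{i}$ converges in $C$. By properness of the action on the interior of $\hat{D}$, that subsequence of the $h_{i}$ is relatively compact in $\hGa$, so $u\in C$.

Take a return sequence for $(u,a)$ with $a=c_{1}^{\otimes p}$. The set $\pi(C)$ is open in $Y$ and consists of accumulation points of orbits, so $\pi u$ is interior to $D\cap Y$ in $Y$. By (c), $Y$ is spanned by a proper projective subspace of $X$. This subspace is a hyperplane, because $\dim Y=\dim Z_{a}$ and $Z_{a}$ contains all the hyperplanes through $a$. Since $\pi a=0$, the vector $\pi u$ is a sum of at most $k-1$ points of this hyperplane. Choose hyperplanes $\lambda_{1}$ and $\lambda_{2}$, both different from it, such that $\lambda_{2}$ passes through one of the points and $\lambda_{1}$ passes through the others. Then $\lambda_{1}\otimes\lambda_{2}^{\otimes(p-1)}$ is nonnegative on $D$, is nonzero on $Y$, and vanishes at $\pi u$, a contradiction.

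Hence $p=1$. Then $C=C_{J}$, and the uniform lattice $\Ga\cap G$ is cocompact on $\Om$.
\end{proof}

\begin{example}\label{degreeexample}
Let $p\geq1$. Let $C\subset J^{(p)}$ consist of the vectors on which all the functionals $\lambda^{\otimes p}$ are positive, and let $\cC$ be the part of $\Om$ over which the convex hull $D$ of the vectors $c^{\otimes p}$ lies. By the theorem of Carath\'eodory, a point of $D\cap C$ has the form $v=\sum_{r=1}^{s}c_{r}^{\otimes p}$ with $s\leq N$, and then $e=\sum c_{r}$ lies in $C_{J}$. For every $\lambda$,
\begin{align*}
N^{1-p}\lambda(e)^{p}\leq\lambda^{\otimes p}(v)\leq\lambda(e)^{p}.
\end{align*}
Since $G_{J}$ is transitive on the rays of $C_{J}$, it acts cocompactly on $\cC$, and so does each of its uniform lattices. Hence every uniform lattice and every degree occur in case (2) of Theorem B. For real symmetric matrices, $C$ is the cone of positive forms of degree $2p$ and $D$ is the cone of sums of $2p$th powers of linear forms.
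\end{example}

\end{document}
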